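# Non-holomorphic proper harmonic maps between complex balls that are analytic up to the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a proper harmonic embedding $\mathbb B^2\to\mathbb B^N$, for the Bergman metrics, that is real analytic across the boundary and is neither holomorphic nor antiholomorphic. Thus no boundary regularity assumption forces proper harmonic maps between balls to be holomorphic or antiholomorphic. For every $m\ge2$ we also give non-holomorphic harmonic diffeomorphisms of $\mathbb B^m$ of class $C^{m+1}$ on the closed ball.

## 1. Introduction

Give the unit ball $\mathbb B^m\subset\mathbb C^m$ its Bergman metric. Graham [G] proved that a harmonic function in $C^m(\overline{\mathbb B^m})$ is pluriharmonic. Siu [S] proved that a harmonic map between compact ball quotients that has real rank at least four somewhere is holomorphic or antiholomorphic. The corresponding question for proper maps goes back to the work of Li and Ni [LN].

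**Problem.** Let $m\ge2$. Must a proper harmonic map $\mathbb B^m\to\mathbb B^N$ that is sufficiently smooth up to the boundary be holomorphic or antiholomorphic?

**Previous results.** Li and Ni obtained this conclusion for maps that are $C^2$ up to the boundary, under additional hypotheses such as pluriharmonicity or differential conditions on the boundary. Li and Simon [LS] treated strictly pseudoconvex domains. Barletta and Dragomir [BD] derived a compatibility system for the boundary values. Chen and Li [CL] extended Graham's linear theorem to several families of bounded symmetric domains.

On the existence side, Donnelly [D1] constructed harmonic extensions of nondegenerate contact maps, with finite boundary regularity. In [D2] he found examples with continuous noncontact boundary values. Benoist and Hulin [BH] showed that every quasi-isometric map between rank one symmetric spaces is at bounded distance from a harmonic map. To my knowledge, neither rigidity nor a counterexample was known for maps that are $C^\infty$ up to the boundary.

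Our main result answers the Problem negatively in every regularity class.

**Theorem A.** *For all sufficiently large $N$ there is a proper harmonic embedding $u:\mathbb B^2\to\mathbb B^N$ that extends real analytically to a neighbourhood of $\overline{\mathbb B^2}$ and is neither holomorphic nor antiholomorphic.*

As a complement, rigidity fails one derivative above Graham's threshold in every dimension, even for diffeomorphisms.

**Theorem B.** *Let $m\ge2$. Every contactomorphism of $S^{2m-1}$ sufficiently $C^\infty$-close to the identity is the boundary value of a harmonic diffeomorphism of $\mathbb B^m$ that belongs to $C^{m+1}(\overline{\mathbb B^m})$. Some of these diffeomorphisms are neither holomorphic nor antiholomorphic.*

In Theorem B the existence of an extension is due to Donnelly, and the point is the regularity exponent. Theorem A is the principal new result. I do not decide the $C^\infty$ problem for $m\ge3$ or for small $N$.

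**Method.** The starting point is the idea of Matsumoto [M]. He expands a harmonic map at infinity up to the resonant order, where undetermined coefficients and logarithms may appear. He then reads a condition on the map at that order as an exact equation for its boundary data, in his case the conformal geodesic equation.

We apply this idea to the condition of analyticity, for maps built from spherical harmonics. The equation becomes a polynomial equation for their bidegrees (§2). A Pell equation provides six integer solutions (§3). Their six amplitudes have to satisfy only five local constraints. The remaining parameter cancels one further, global, obstruction (§4).

**Conventions.** Put $t=|z|^2$ and $s=1-t$. We scale the metric to $|v|^2/s+|\langle v,z\rangle|^2/s^2$, which has holomorphic sectional curvature $-4$. Set
$$a^{ij}=\delta_{ij}-z_i\bar z_j,\qquad \Box=\sum a^{ij}\partial_i\partial_{\bar j},\qquad R=\sum z_i\partial_i .$$
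The Laplacian is $\Delta=4s\Box$. The tension field is $\tau(u)=4s\,\mathcal N(u)/(1-|u|^2)$, where
$$\mathcal N(u)=(1-|u|^2)\Box u+\sum a^{ij}\big(\langle u_i,u\rangle u_{\bar j}+\langle u_{\bar j},u\rangle u_i\big).\tag{1}$$
In §§2–4 we take $m=2$, and a prime denotes $d/ds$.

## 2. Equivariant maps and the obstruction polynomial

A *mode* is a pair $(p,q)\neq(0,0)$ of nonnegative integers. Write
$$k=p+q,\qquad d=p-q,\qquad b=q(p+1).$$
Let $Y:\mathbb C^2\to\mathbb C^{k+1}$ list an orthonormal basis of the harmonic polynomials of bidegree $(p,q)$, scaled so that $|Y|^2=t^k$. This map is equivariant for a unitary representation of $U(2)$.

Given real functions $h(s)$ and $G(s)$ with $h(0)=0$ and $h'(0)=1$, put $\kappa=sh'/h$ and $M=sG/h$. The *mode equation* is
$$stF''-[2+ks+t(\kappa-1)]F'=cF,\qquad c=q(p-\kappa)+dM.\tag{2}$$
In terms of $g=t^qF$ it reads
$$\Big(\frac{t^{d+2}g'}{sh}\Big)'=\frac{t^d\,(b+d\,tM)\,g}{s^2h}.\tag{3}$$

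Take finitely many modes, solutions $F_j$ of (2), and weights $w_j>0$. Put $E_j=tF_j'-q_jF_j$ and
$$\Gamma=\sum w_jt^{k_j-1}F_jE_j,\qquad D=\sum w_jd_jt^{k_j-1}F_j^2,\qquad S=\sum w_jt^{k_j-1}(sE_j^2+b_jF_j^2).$$

**Lemma 1.** *Suppose that $h>0$ on $(0,1]$, and that the $F_j$ are real, Lipschitz on $[0,1]$, and $C^2$ solutions of (2) on $(0,1)$. Suppose also that*
$$\Gamma=G,\qquad D=h'+2G.\tag{4}$$
*Put $W=\sum w_j$. Then $u=W^{-1/2}(\sqrt{w_j}\,F_jY_j)_j$ is a proper harmonic map from $\mathbb B^2$ into a unit ball.*

*Proof.* We have $(\sum w_jt^{k_j}F_j^2)'=2\Gamma-D=-h'$. Throughout, we normalize $F_j(0)=1$, so this gives $1-|u|^2=h/W$. Hence $u$ is proper.

By equivariance, $\langle u_i,u\rangle=A\bar z_i$ and $\langle u_{\bar i},u\rangle=A^*z_i$ for radial functions $A,A^*$. Since
$$R(FY)=(pF-tF')Y,\qquad \bar R(FY)=(qF-tF')Y,$$
we find $A+A^*=h'/W$ and $A^*=-\Gamma/W$. The equation $\mathcal N(u)=0$ becomes
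$$\Box u+\frac{sW}{h}(A\bar Ru+A^*Ru)=0.$$
Since $\Box(FY)=[stF''-(1+(k+1)s)F'-pqF]Y$, this is exactly (2) for each mode.

Thus $u$ is harmonic away from the origin. Being Lipschitz, it is weakly harmonic across the origin. Elliptic regularity makes it real analytic in $\mathbb B^2$. ∎

We will need an identity that holds without assuming (4). Multiplying (3) by $w_jg_j$ and summing gives
$$\Big(\frac{t^2\Gamma}{sh}\Big)'=\frac{tS}{s^2h}+\frac{t^2GD}{sh^2}.$$
Define
$$\Phi=\frac{t\,(S+2stG^2/h)}{s^2h^2}.$$
Then
$$\Big(\frac{t^2G}{sh^2}\Big)'-\Phi=\frac1h\left[\Big(\frac{t^2(G-\Gamma)}{sh}\Big)'+\frac{t^2G\,(D-h'-2G)}{sh^2}\right].\tag{5}$$

### The expansion at infinity

Suppose that $h$ and $G$ are holomorphic near $s=0$. Put $\rho=s/t$ and expand
$$K:=\frac{t(\kappa-1)}s=K_0+K_1\rho+\cdots,\qquad L:=tM=-\varepsilon+L_1\rho+L_2\rho^2+\cdots.$$
Prescribing $\varepsilon,K_0,K_1,L_1,L_2$ is equivalent to prescribing the 2-jets of $h'$ and $G$ at $0$. Equation (3) becomes
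$$\rho(1+\rho)g_{\rho\rho}-[2+\rho(d+K)]g_\rho=(b+dL)g,$$
whose indicial roots are $0$ and $3$.

Put $B=b-\varepsilon d$ and substitute $g=1+g^{(1)}\rho+g^{(2)}\rho^2+\cdots$. The first two orders give
$$g^{(1)}=-\tfrac12B,\qquad g^{(2)}=\tfrac14B(B+d+K_0)-\tfrac12dL_1.\tag{6}$$
At the next order $g^{(3)}$ drops out, leaving the condition
$$(B+2d+2K_0-2)g^{(2)}+(K_1+dL_1)g^{(1)}+dL_2=0.$$
Four times the left side is
$$P(p,q)=B(B+d)(B+2d-2)+K_0B(3B+4d)-4L_1d(B+d)+\beta B+\gamma d,\tag{7}$$
where
$$\beta=2K_0^2-2K_0-2K_1,\qquad \gamma=4L_2-4L_1(K_0-1).$$
By the Frobenius method, **if $P(p,q)=0$, then every solution of (2) is holomorphic at $s=0$.** The numbers $\varepsilon,K_0,L_1,\beta,\gamma$ can be prescribed freely.

## 3. Six integer zeros of the obstruction

**Proposition 2.** *There is a sequence of parameters $(\varepsilon,K_0,K_1,L_1,L_2)$ and positive integers $(n,x,y,r)$ such that $P$ vanishes at the six modes*
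$$(1,0),\quad(n,0),\quad(0,x),\quad(0,y),\quad(1,3y+5),\quad(r,r-1).\tag{8}$$
*Along the sequence,*
$$\varepsilon\to0^+,\qquad r\to\infty,\qquad r^2/n\to0,\qquad x/n\to3,\qquad y/n\to8,$$
$$\frac{K_0}{\varepsilon n}\to-11,\qquad \frac{K_1}{\varepsilon n^2}\to12,\qquad \frac{L_1}{\varepsilon n}\to-\frac12,\qquad \frac{L_2}{\varepsilon n^2}\to0.\tag{9}$$

*Proof.* **Step 1: reduction to two equations.** Given $\varepsilon,n,x,y$, define
$$\lambda=\frac{(1-\varepsilon^2)(x+y)+\varepsilon(2-\varepsilon)n+2+2\varepsilon-\varepsilon^2}{1-3\varepsilon+3\varepsilon^2}$$
and set
$$\begin{aligned}
K_0&=-\varepsilon(1-\varepsilon)\lambda, & 4L_1&=\varepsilon[\varepsilon(4-3\varepsilon)\lambda-(2-\varepsilon)n+\varepsilon],\\
\beta&=-\varepsilon(1-\varepsilon)[(2-\varepsilon)n+(1+\varepsilon)xy],\quad & \gamma&=\varepsilon\beta-\varepsilon(1-\varepsilon)(2-\varepsilon)n .
\end{aligned}\tag{10}$$
Put $J=(4-6\varepsilon^2)\lambda+(1+\varepsilon)(2-\varepsilon)n+2(2+\varepsilon)(1+2\varepsilon)$. Then
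$$\begin{aligned}
P(p,0)&=-\varepsilon(1-\varepsilon)(2-\varepsilon)\,p(p-1)(p-n),\\
P(0,q)&=-\varepsilon(1-\varepsilon^2)\,q(q-x)(q-y),\\
P(1,q)&=\varepsilon q\,[(1+\varepsilon)(2+\varepsilon)(q+1)^2-J(q+1)-2(1-\varepsilon^2)(x+2)(y+2)],\\
P(r,r-1)&=(r^2-1)\,[r^2(r^2-1-3\varepsilon+3K_0)-\varepsilon(1-\varepsilon^2)(x+1)(y+1)].
\end{aligned}$$
The first two identities follow by comparing coefficients in (7). The last two are cubics in $q$ and in $b=r^2-1$, respectively. To verify them, compare the two top coefficients and use the values $P(1,0)$, $P(1,-1)=P(0,-2)$ and $P(0,-1)$ given by the first two identities.

The first four modes in (8) are therefore zeros of $P$. The fifth is a zero if
$$A_1n=A_2(y+2)-A_3(x+2)-A_4,\tag{11}$$
where
$$\begin{aligned}
A_1&=(2-\varepsilon)(1-\varepsilon)(1+3\varepsilon+3\varepsilon^2), & A_2&=(1+\varepsilon)(2-11\varepsilon+15\varepsilon^2+3\varepsilon^3),\\
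A_3&=\tfrac13(1-\varepsilon^2)(14-6\varepsilon-12\varepsilon^2), & A_4&=-4+6\varepsilon+10\varepsilon^2+6\varepsilon^3-6\varepsilon^4 .
\end{aligned}$$

Put $\xi=x+1$, $\eta=y+1$, $\sigma=r^2$ and $a=\varepsilon(1-\varepsilon^2)$. Eliminating $n$ by (11), write
$$1+3\varepsilon-3K_0=a_0+a_1\xi+a_2\eta .$$
Here $a_i\in\mathbb Q(\varepsilon)$ and $a_1,a_2=O(\varepsilon)$. The sixth mode is a zero if $\sigma(\sigma-a_0-a_1\xi-a_2\eta)=a\xi\eta$. Equivalently,
$$\Big(\xi+\frac{a_2\sigma}a\Big)\Big(\eta+\frac{a_1\sigma}a\Big)=\alpha\sigma^2-\frac{a_0\sigma}a,\qquad \alpha=\frac{a+a_1a_2}{a^2}\sim\frac1\varepsilon.\tag{12}$$

**Step 2: an initial integer solution.** Take $\varepsilon=1/T$, $x=-1$ and $r=0$. Then (12) holds for every $y$. The polynomials
$$T^4A_1=(2T-1)(T-1)(T^2+3T+3),\qquad T^4A_2=(T+1)(2T^3-11T^2+15T+3)$$
are coprime. So the greatest common divisor of their values at an integer $T$ divides a fixed nonzero integer. Let $Q$ be the odd part of that integer.

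Choose $T$ large and even, with $T\equiv-1\pmod{9Q}$. Then $T^4A_1$ is odd and congruent to $6$ modulo $9Q$. Hence the greatest common divisor divides $3$. Both $T^4A_3$ and $T^4A_4$ are integers divisible by $3$. Therefore (11) with $x=-1$ has integer solutions $(n_0,y_0)$, and $y_0$ runs through an infinite arithmetic progression.

**Step 3: a Pell equation.** For each such $T$ choose a rational $\theta>0$ so that $\theta^2/\alpha\to8/3$ as $T\to\infty$. Put
$$v_0=\frac{y_0+1}\theta,\qquad \frac1\mu=v_0+\frac{a_0}{a\alpha}.$$
Choose $y_0>0$ so that $\mu$ is positive and is not a rational square. This is possible because an infinite nonconstant arithmetic progression of rationals cannot consist of squares.

Whenever $\sigma=\mu v(v+v_0)$, the formulas
$$\xi=\frac\alpha\theta(\sigma-v)-\frac{a_2\sigma}a,\qquad \eta=\theta(\sigma+v+v_0)-\frac{a_1\sigma}a\tag{13}$$
solve (12). Define $n$ by (11). At $\sigma=v=0$ we recover the solution of Step 2.

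The Pell equation $I_1^2-\mu I_2^2=1$ has arbitrarily large positive integer solutions with $I_1\equiv1$ and $I_2\equiv0$ modulo any prescribed integer. For these solutions set
$$v=\tfrac12v_0(I_1-1),\qquad r=\tfrac12\mu v_0I_2 .$$
Then $r^2=\mu v(v+v_0)$, and we may arrange that $r$ and $v$ are integers divisible by any prescribed integer. The numbers $x,y,n$ differ from $-1,y_0,n_0$ by fixed rational linear combinations of $r^2$ and $v$. So they too are integers.

For fixed $T$ we have $v=O(r)$. Hence, as $r\to\infty$,
$$x/r^2\to\alpha/\theta-a_2/a,\qquad y/r^2\to\theta-a_1/a .$$
As $T\to\infty$, both limits tend to $+\infty$ and their ratio tends to $3:8$. Also $A_2/A_1\to1$ and $A_3/A_1\to7/3$. Taking $r$ sufficiently large for each $T$ gives the asserted limits for $n,x,y,r$. The limits (9) then follow from (10) and the definitions of $\beta$ and $\gamma$. ∎

## 4. Proof of Theorem A

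We work far out in the sequence of Proposition 2. Number the modes (8) by $j=0,\dots,5$, and put
$$X=ns,\qquad \mathbb D=\{s\in\mathbb C:|X|<1\},\qquad \Omega=\mathbb D\cup[0,1).$$
We have $(\log(h/s))'=K/t$ and $G=hL/(st)$. By (9), the prescribed 2-jets of $f=h'$ and $G$ are therefore
$$f=1+\varepsilon(-22X+18X^2),\qquad G=\varepsilon(-1-X/2),\tag{14}$$
up to errors $o(\varepsilon)$ in the coefficients of $X$ and $X^2$.

Let $\mathcal K$ be the set of pairs $(f,G)$ of functions on $\Omega$ that are holomorphic on $\mathbb D$, are real and continuous on $[0,1)$, have exactly the prescribed 2-jets, and satisfy
$$|G|\le C_1\varepsilon,\qquad |f-1|\le C_2\varepsilon\qquad\text{on }\Omega.$$
The constants $C_1,C_2\ge50$ will be fixed in §4.3. We use the Fréchet topology of uniform convergence on compact subsets of $\mathbb D$ and of $[0,1)$. The set $\mathcal K$ is closed and convex. It is nonempty: take the jet polynomials on $\mathbb D$ and continue them as constants on $[1/n,1)$.

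Below, $C$ denotes absolute constants, **independent of $C_1$ and $C_2$**. Estimates hold far enough out in the sequence, depending on $C_1$ and $C_2$, and are uniform on $\mathcal K$.

For $(f,G)\in\mathcal K$ put $h=\int_0^sf$. On $\Omega$ we then have
$$h/s=1+o(1),\qquad \kappa=1+o(1),\qquad |M|\le2C_1\varepsilon.$$

### 4.1. Solving the mode equations

**Lemma 3.** *For each $j$, equation (2) has a solution $F_j$ with $F_j(0)=1$ that is holomorphic on $\mathbb D$ and is positive and Lipschitz on $[0,1]$. Both $F_j$ and $F_j'$ depend continuously on $(f,G)\in\mathcal K$. Moreover:*

*(a) $|F_0-1|+|F_0'|\le CC_1\varepsilon$ on $\Omega$.*

*(b) For $1\le j\le4$, $|F_j|+|F_j'|/n\le C(1+|X|)^2$ on $\Omega$. Locally uniformly in $|X|<1$,*
$$F_1\to1,\qquad F_2\to1+\tfrac32X,\qquad F_3\to1+4X,\qquad F_4\to1.$$

*(c) $|F_5|+|sE_5^2|/b_5\le C$ on $\Omega$. Uniformly on $\mathbb D$, $F_5\to1$ and $sE_5^2/b_5\to0$.*

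*Proof.* Start at $t=0$. With $\chi=\exp\int_0^t(1+\kappa)s^{-1}\,dt$, solve the Volterra equation
$$F_t=t^{-k-2}\chi^{-1}\int_0^t t^{k+1}\chi\,\frac{cF}{s}\,dt,\qquad F|_{t=0}=1.$$
This gives a solution of (2). Its logarithmic derivative $U=F_t/F$ satisfies
$$stU_t=c-U\,[2+ks+t(\kappa-1)+stU],\qquad \limsup_{t\to0}|U|\le\frac{\sup|c|}{k+2}.\tag{15}$$
We bound $U$ by barriers as $t$ increases.

*The case $j=0$.* Here $|c|\le2C_1\varepsilon$, and the bracket in (15) exceeds $1$ at $U=\pm2C_1\varepsilon$. Hence $|U|\le2C_1\varepsilon$.

*The cases $1\le j\le4$.* We have $c=o(k)$ for $j=1,4$, and $c=-(1+o(1))k$ for $j=2,3$. Put $\zeta=ks$. At $U=\pm2k/(3+\zeta)$, the product of $|U|$ and the bracket is at least
$$k\Big(1+\frac{\zeta^2+3}{(\zeta+3)^2}-o(1)\Big)\ge\Big(\frac54-o(1)\Big)k>|c|.$$
These barriers widen as $t$ increases. Hence $|U|\le2k/(3+ks)$.

*The case $j=5$.* Here $0<c\le b$, so $0\le U\le b$. The function $V=tU$ satisfies $stV_t\le b-sV^2$, and so $V\le\sqrt{b/s}$.

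In every case $U$ is bounded. Thus $F$ is positive and Lipschitz on $[0,1]$, and we rescale it so that $F=1$ at $s=0$. The stated bounds on $[0,1)$ follow. For (b), integration gives $F\le(1+ks/3)^2$. For (c), use $F\le1$, $E=-(V+q)F$ and $q^2\le b$.

Since $P(p,q)=0$, the function $F$ continues holomorphically to $\mathbb D$. In the variable $X$, equation (2) is
$$XtF_{XX}-[2+(k/n)X+t(\kappa-1)]F_X=(c/n)F.\tag{16}$$
Put $m_0=C_1\varepsilon$, $m_1=\dots=m_4=n$ and $m_5=b_5$. Then $|c|\le Cm_j$ on $\mathbb D$, and at $X=1/2$ we already know that
$$|F-1|+|F_X|\le Cm_j/n.\tag{17}$$
Gronwall's inequality along arcs and radii extends (17) to $1/2\le|X|<1$. The maximum principle then extends it to $\mathbb D$. This gives all the bounds on $\mathbb D$. It also gives the limits in (c), because $b_5/n\to0$.

For the limits in (b), consider a subsequential limit on $\{|X|<1\}\cup[0,\infty)$. It solves
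$$XF_{XX}-(2+\bar kX)F_X=\bar cF,\qquad (\bar k,\bar c)=(1,0),\ (3,-3),\ (8,-8),\ (24,0).$$
The polynomial listed in (b) solves the same equation. The Wronskian of the two solutions is a constant multiple of $X^2e^{\bar kX}$. It has polynomial growth, so it vanishes. Both solutions equal $1$ at $0$, so they agree.

Continuity in $(f,G)$ follows from dominated convergence in the Volterra equation, continuous dependence for linear ODEs, and the maximum principle near $s=0$. ∎

### 4.2. Choosing the weights

Write
$$w_0=1+\varepsilon\omega_0,\qquad w_j=\frac{\varepsilon\omega_j}n\quad(1\le j\le4),\qquad w_5=\frac{\varepsilon\omega_5}{b_5}.$$
We impose
$$D=f+2G+O(s^3),\qquad \Gamma=G+O(s^2).\tag{18}$$
These are five linear equations in six unknowns. By (6), their coefficients depend only on the prescribed jets.

Lemma 3 gives the following limits for the coefficient of $\varepsilon\omega_j$ in $D$, $\Gamma$ and $S$. Here $\zeta=\bar kX$, with $\bar k=1,3,8,24$ for $j=1,2,3,4$.

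| $j$ | $D$ | $\Gamma$ | $S$ |
|---|---|---|---|
| $1$ | $e^{-\zeta}$ | $0$ | $0$ |
| $2,3$ | $-\bar ke^{-\zeta}(1+\frac\zeta2)^2$ | $-\frac{\bar k}2e^{-\zeta}(1+\frac\zeta2)(1+\zeta)$ | $\bar ke^{-\zeta}\big[\frac\zeta4(1+\zeta)^2+(1+\frac\zeta2)^2\big]$ |
| $4$ | $-24e^{-\zeta}$ | $-24e^{-\zeta}$ | $24(\zeta+2)e^{-\zeta}$ |
| $5$ | $0$ | $-\frac12 \bmod X^2$ | $1$ |

The $\Gamma$ entry for $j=5$ follows from (6) and (9).

For $j=0$, (6) gives $g^{(1)}=\varepsilon/2$ and $g^{(2)}=(\frac14+o(1))\varepsilon n$. For bounded $\omega_0$, this mode therefore contributes $\varepsilon(1+X)/2+o(\varepsilon)$ to the 1-jet of $\Gamma$. By (17), it contributes $1+\varepsilon\omega_0+o(\varepsilon)$ to $D$ and $o(\varepsilon)$ to $S$ on $\mathbb D$.

Using (14), the system (18), divided by $\varepsilon$, converges to a system equivalent to
$$\begin{aligned}
\omega_0+\omega_1-3\omega_2-8\omega_3-24\omega_4&=-2,\\
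-\omega_1+576\omega_4&=-23,\\
\tfrac12\omega_1+\tfrac{27}4\omega_2+128\omega_3-6912\omega_4&=18,\\
3\omega_2+8\omega_3+48\omega_4+\omega_5&=3,\\
9\omega_2+64\omega_3-2304\omega_4&=4.
\end{aligned}$$
Set $\omega_4=\nu/576$. The system is nonsingular in the other five unknowns, and it gives
$$\omega_1=23+\nu,\qquad \omega_2=\frac{6-14\nu}{45},\qquad \omega_3=\frac{7+17\nu}{160},\qquad \omega_5=\frac94 .$$
Hence the exact system (18) has a solution that is affine in $\nu$ and converges to this one. For $\nu\in[\frac1{20},\frac15]$, all six weights $w_j$ are positive and all $\omega_j$ are bounded.

Now consider the residue of $\Phi$ at $s=0$. On $\mathbb D$ we have $s^4\Phi=S+o(\varepsilon)$. Reading the coefficient of $X^3$ from the table gives
$$\frac{\operatorname{Res}_{s=0}\Phi}{\varepsilon n^3}=\frac{24^4}6\,\omega_4-\frac{3^4\omega_2+8^4\omega_3}{24}+o(1)=\frac{947\nu-95}{12}+o(1).$$
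For fixed $(f,G)$ the residue is affine in $\nu$, and it has opposite signs at $\nu=\frac1{20}$ and $\nu=\frac15$. So there is a unique $\nu=\nu(f,G)\in(\frac1{20},\frac15)$ for which
$$\operatorname{Res}_{s=0}\Phi=0,\tag{19}$$
and it depends continuously on $(f,G)$. We use these weights from now on.

### 4.3. The fixed point

By (19), the function $\Psi(s)=-\int_s^1\Phi$, defined for $0<s<1$, continues to a single-valued meromorphic function on $\mathbb D$. Its only pole is at $0$ and has order at most three. Define
$$\widetilde G=\frac{sh^2\Psi}{t^2},\qquad \widetilde f=D-2\widetilde G,\qquad \mathcal T(f,G)=(\widetilde f,\widetilde G).$$
Both new functions are holomorphic on $\mathbb D$, and real and continuous on $[0,1)$. We claim that $\mathcal T(\mathcal K)\subset\mathcal K$.

*Jets.* By (18), the right side of (5) has at most a simple pole at $0$. The left side is the derivative of the meromorphic function $t^2G/(sh^2)-\Psi$. This function therefore has no pole, which means that $\widetilde G-G=O(s^3)$. Then (18) gives $\widetilde f-f=O(s^3)$.

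*Bounds.* We have $|t^{k_j-1}|\le C$ on $\Omega$ for every $j$. For $1\le j\le4$ we also have $t^{k_j-1}\le e^{-X/2}$ on $[0,1)$. Lemma 3 thus yields, on $\Omega$,
$$|S|\le C\varepsilon,\qquad |\Phi|\le C\varepsilon\frac{|t|}{|s|^4},\qquad |D-1|\le C(1+C_1)\varepsilon .$$
In the first two estimates, the terms involving $C_1$ are of size $C_1^2\varepsilon^2$ and have been absorbed.

For real $s\in(0,1)$, integration gives $|\Psi|\le C\varepsilon t^2/s^3$. Integrating from $X=1/2$ along arcs and radii gives $|\Psi|\le C\varepsilon n^3$ for $1/2\le|X|<1$. By the maximum principle,
$$|\widetilde G|\le C\varepsilon,\qquad |\widetilde f-1|\le C(1+C_1)\varepsilon\qquad\text{on }\Omega.$$
Choose $C_1$ large, then $C_2$ large, and then fix a sufficiently late member of the sequence. This proves the claim.

The map $\mathcal T$ is continuous, by Lemma 3 and dominated convergence. Its image is relatively compact: Montel's theorem applies on $\mathbb D$, and the derivatives of $\widetilde f$ and $\widetilde G$ are uniformly bounded on compact subsets of $(0,1)$. By the Schauder–Tychonoff theorem, $\mathcal T$ has a fixed point.

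At a fixed point, $D=h'+2G$ and $\Psi=t^2G/(sh^2)$. By (5), the function $t^2(G-\Gamma)/(sh)$ is constant. Since $G$ and $\Gamma$ are bounded, letting $t\to0$ shows that the constant is zero. Thus (4) holds, and Lemma 1 gives a proper harmonic map $u$.

Each $F_j$ is holomorphic near $s=0$, so $u$ is real analytic across the unit sphere. The first block of $u$ is a positive multiple of $F_0(1-|z|^2)\,z$, which is an embedding by Lemma 3(a).

On the sphere, $u$ has a nonzero block of bidegree $(0,x)$ and a nonzero block of bidegree $(1,0)$. It is therefore neither holomorphic nor antiholomorphic. The target dimension is $\sum(k_j+1)$, and the totally geodesic linear inclusions of balls give all larger dimensions. ∎

## 5. Proof of Theorem B

Let $\varphi$ be the contactomorphism. In this section $o(1)$ refers to $\varphi\to\mathrm{id}$ in $C^\infty$. As in [D1], we construct an approximate solution and then correct it.

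**Step 1: the expansion.** Near the sphere,
$$\sum a^{ij}\partial_i\otimes\partial_{\bar j}=\sum_\alpha Z_\alpha\otimes\bar Z_\alpha+\frac st\,R\otimes\bar R,$$
where the $Z_\alpha$ form a local orthonormal frame of $(1,0)$-vectors tangent to the spheres $|z|=\text{const}$.

Extend $\varphi$ to a smooth map $u$ that tends to the identity with $\varphi$. The contact condition says that $\langle Z_\alpha u,u\rangle$ and $\langle\bar Z_\alpha u,u\rangle$ are $O(s)$. Hence $\mathcal N(u)=O(s)$.

Suppose that $\mathcal N(u)=O(s^j)$ with $1\le j\le m+1$. Replace $u$ by $u+s^jv$, cut off away from the sphere, where $v=a\varphi+v^\perp$ is constant along rays and $\langle v^\perp,\varphi\rangle=0$. Since
$$\Box(s^jv)=j(j-m)s^{j-1}v+O(s^j),$$
we still have $\mathcal N(u)=O(s^j)$. Moreover,
$$\langle\mathcal N(u),u\rangle=(1-|u|^2)\langle\Box u,u\rangle+2\sum_\alpha\langle Z_\alpha u,u\rangle\langle\bar Z_\alpha u,u\rangle+\frac{2s}t\langle Ru,u\rangle\langle\bar Ru,u\rangle .$$
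The middle term changes only by $O(s^{j+1})$. So the coefficient of $s^j$ in $\langle\mathcal N(u),u\rangle$ depends on $v$ only through the pointwise value of $a$. Its linearization at $u=\mathrm{id}$, $v=0$ is
$$a\mapsto j(j-m-2)\,a.$$

Next consider the coefficient of $s^j$ in the component of $\mathcal N(u)$ orthogonal to $\varphi$. Derivatives of $v$ enter it only through
$$\langle Z_\alpha v,\varphi\rangle=Z_\alpha a-\langle v,\bar Z_\alpha\varphi\rangle$$
and the analogous expression with $\bar Z_\alpha$. Once $a$ is chosen, this coefficient therefore depends pointwise on $v^\perp$. By (1), its linearization in $v^\perp$ at the identity is
$$v^\perp\mapsto[\,j(j-m)-j-1\,]\,v^\perp .$$

Both multipliers are nonzero for $1\le j\le m+1$. The finite-dimensional implicit function theorem, applied first to $a$ and then to $v^\perp$, gives a smooth $v$ for which $\mathcal N(u)=O(s^{j+1})$. This $v$ tends to $0$ in $C^\infty$ as $\varphi\to\mathrm{id}$.

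After $m+1$ steps we obtain a map $\tilde u$ with boundary value $\varphi$ such that
$$\tilde u\to\mathrm{id}\ \text{ in }C^\infty(\overline{\mathbb B^m}),\qquad |\mathcal N(\tilde u)|=o(1)\,s^{m+2}.$$
We have $(1-|\tilde u|^2)/s\to1$, and both $\langle Z_\alpha\tilde u,\tilde u\rangle$ and $\langle\bar Z_\alpha\tilde u,\tilde u\rangle$ are $o(1)s$. So, in the Bergman metrics, $d\tilde u$ distorts lengths by a factor $1+o(1)$ uniformly, and $|\tau(\tilde u)|=o(1)s^{m+1}$.

**Step 2: the correction.** By Hamilton's solution of the Dirichlet problem for nonpositively curved targets [H], on each ball $|z|\le r_0<1$ there is a harmonic map $u$ with the boundary values of $\tilde u$. Let $\varrho=\operatorname{dist}(u,\tilde u)$.

The normal bundle of a geodesic in $\mathbb B^m$ splits into $2m-2$ parallel directions of curvature $-1$ and one of curvature $-4$. On a geodesic of length $\varrho$, in a direction of curvature $-\ell^2$, the index form is at least $\ell\tanh(\ell\varrho)$ times the squared value at either endpoint. Where $\varrho>0$, the second variation formula therefore gives
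$$\Delta\varrho\ge(1-o(1))\,\psi(\varrho)-|\tau(\tilde u)|,\qquad \psi(\varrho)=(2m-2)\tanh\varrho+2\tanh2\varrho .\tag{20}$$
The function $\psi$ is increasing, and its derivative at $0$ is $2m+2$.

At $\mu=m+\frac12$ we have $4\mu(\mu-m)=2m+1$. So we can fix $\mu\in(m+\frac12,m+1)$ with $4\mu(\mu-m)<2m+2$. Note that
$$\Delta s^\mu=4\mu(\mu t-m)s^\mu\le4\mu(\mu-m)s^\mu .$$
Fix a small $\delta>0$ and take $\varphi$ close enough to the identity. By (20), $\Delta(\varrho-\delta s^\mu)>0$ wherever $\varrho>\delta s^\mu$. The maximum principle gives $\varrho\le\delta s^\mu$.

By Cheng's gradient estimate [C] and Schauder theory, harmonic maps from a fixed geodesic ball into a fixed bounded subset of $\mathbb B^m$ have uniform interior bounds on all derivatives. Letting $r_0\to1$ along a subsequence, we obtain a harmonic map $u$ on $\mathbb B^m$ with $\operatorname{dist}(u,\tilde u)\le\delta s^\mu$. In Euclidean terms,
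$$|u-\tilde u|\le C\delta s^{\mu+1/2}.$$

**Step 3: regularity.** Move $z$ and $\tilde u(z)$ to the origin by automorphisms and apply the same interior estimates. Together with Cauchy's estimates for the automorphisms, they give $|\partial^lu|\le C_ls^{-l}$ for every $l$. Interpolation on Euclidean balls of radius comparable to $s$ yields
$$|\partial^j(u-\tilde u)|\le C_l\,s^{-j}\big(\delta s^{\mu+1/2}\big)^{1-j/l}\qquad(j<l).$$
Since $\mu+\frac12>m+1$, for large $l$ the exponent of $s$ is positive for all $j\le m+1$. Hence $u\in C^{m+1}(\overline{\mathbb B^m})$, with boundary value $\varphi$. For small $\delta$ the map $u$ is also $C^1$-close to the identity. Being proper, it is a diffeomorphism of $\mathbb B^m$.

Finally, let $\varphi\ne\mathrm{id}$ be a short-time flow of a contact Hamiltonian that vanishes on an open subset of the sphere. A holomorphic extension would agree with the identity on that subset, hence everywhere, which is impossible. An extension that is $C^1$-close to the identity is not antiholomorphic. ∎
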